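\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{longtable}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{remark} \newtheorem{rem}[thm]{Remark}
\theoremstyle{definition} \newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title{Geometric transitions between Calabi--Yau threefolds of Picard number one with few moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $3\le h\le 28$ we connect a simply connected Calabi--Yau threefold with Hodge numbers $(h^{1,1},h^{1,2})=(1,h)$ to the web of Calabi--Yau complete intersections. The construction gives more than a hundred topological types of Picard number one, including one with Euler characteristic $-6$. Each of them is joined to the quintic by three geometric bitransitions.
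\end{abstract}

\maketitle

\section{Introduction}

By a Calabi--Yau threefold we mean a smooth complex projective threefold $X$ with $K_X=0$ and $h^1(\OO_X)=h^2(\OO_X)=0$. Following Reid \cite{Re} and Gross \cite{Gr}, one asks which of them can be reached from the quintic by geometric transitions. We say that these lie in the web. Threefolds of Picard number one are a hard case. They have no birational contractions, so the only way to connect them is to find a degeneration with a projective crepant resolution.

M.~Kapustka \cite{MK} found such degenerations by means of Kustin--Miller unprojections. He connected many families of Picard number one to the web, among them two new Pfaffian families and Borcea's complete intersections in homogeneous spaces. All of these have many moduli. With projected del Pezzo surfaces, G.~Kapustka \cite{GK} came down to $h^{1,2}=23$. Batyrev and Kreuzer \cite{BK} obtained about seventy topological types of Picard number one by conifold transitions from toric hypersurfaces. Their values of $h^{1,2}$ start with $25$ and $28,\dots,41$. Smaller Hodge numbers are known for free quotients \cite{CCM}. For simply connected threefolds of Picard number one, however, we know of no connection to the web with $h^{1,2}<23$.

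The aim of this paper is to supply such connections in almost all of the missing range.

\begin{thm}\label{main}
For every integer $h$ with $3\le h\le 28$ there is a simply connected Calabi--Yau threefold $Y$ with $\Pic Y\cong\ZZ$ and $h^{1,2}(Y)=h$ whose family is connected to the family of quintics by three geometric bitransitions. There are at least $103$ pairwise non-homeomorphic simply connected Calabi--Yau threefolds of Picard number one which are connected to the quintic in this way.
\end{thm}

All threefolds along these connections are projective, and no flops are needed. The proof uses no computer calculation. We do not decide whether the values $h=1,2$ occur in the web; see Remark \ref{limits}.

As in \cite{MK}, each connection comes from a Calabi--Yau threefold of Picard number two with two smoothable contractions. We do not describe it by equations. We obtain it by smoothing two threefolds glued along a K3 surface, a method due to Kawamata and Namikawa \cite{KN} and Tyurin \cite{Ty}. The closest earlier work is that of Lee \cite{Le1,Le2}. He blows up Fano threefolds along curves on the K3 surface and computes the invariants of the smoothing. He also observed that many independent rational curves make the Hodge numbers small, and he obtained Moishezon threefolds with Hodge numbers $(1,1)$ in this way. What we add is a numerical condition on the curves which makes the smoothing projective and determines both of its contractions (Proposition \ref{criterion}). We then satisfy this condition on K3 sections of Fano threefolds of genus $12$.

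\section{Preliminaries}

We use the terminology of \cite{MK}.

\begin{defi}
A \emph{geometric transition} from a Calabi--Yau threefold $Z$ to a Calabi--Yau threefold $Y$ consists of a birational morphism $Z\to\bar Z$ and a smoothing of $\bar Z$ to $Y$. Here $\bar Z$ is a normal Gorenstein projective variety with trivial dualizing sheaf and $h^1(\OO)=h^2(\OO)=0$. Two families are connected by a \emph{geometric bitransition} if some $Z$ admits geometric transitions to a member of each.
\end{defi}

By a $V_{22}$ we mean a smooth Fano threefold $V$ with $\Pic V=\ZZ K_V$ and $-K_V^3=22$. These form one deformation family. They have $b_3=0$ and are anticanonically embedded in $\PP^{13}$. The zero locus of a general section of $(\Lambda^2\mathcal Q)^{\oplus3}$ on the Grassmannian of three-dimensional quotients of $\mathbb C^7$ is a $V_{22}$ (see \cite{Mu}). We denote by $\mathcal X_{44}$ the deformation family of the Calabi--Yau double covers of a $V_{22}$ branched along a smooth member of $|-2K_V|$.

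We shall need three results from deformation theory.

\begin{thm}[{\cite[Thm.~4.2]{KN}}]\label{KN}
Let $X_0=W_1\cup W_2$ be a projective normal crossing union of two smooth rationally connected threefolds. Assume that $S=W_1\cap W_2$ is a K3 surface, anticanonical in both, and that $N_{S/W_1}\otimes N_{S/W_2}\cong\OO_S$. Then $X_0$ is the central fibre of a family over a disc whose total space is smooth and whose other fibres are Calabi--Yau threefolds.
\end{thm}

Here $H^1(\OO_{X_0})=H^2(\OO_{X_0})=0$, so every line bundle on $X_0$ extends to the family after shrinking the disc.

\begin{thm}[{\cite[Prop.~11.4]{KM}}]\label{blowdown}
Let $f\colon X_0\to X_0'$ be a morphism of compact complex spaces with $f_*\OO=\OO$ and $R^if_*\OO=0$ for $i>0$. Then every small deformation of $X_0$ maps to a deformation of $X_0'$ by a morphism which extends $f$ and has the same properties.
\end{thm}

\begin{thm}[\cite{Fr,Ti}]\label{conifold}
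Let $Z$ be a Calabi--Yau threefold, and let $Z\to\bar Z$ contract $\delta$ disjoint curves with normal bundle $\OO(-1)^2$ to nodes. Suppose that their classes span a space of dimension $r$ and satisfy a linear relation with all coefficients non-zero. Then $\bar Z$ has a smoothing $Y$, and
$$\pi_1(Y)=\pi_1(Z),\qquad b_2(Y)=b_2(Z)-r,\qquad h^{1,2}(Y)=h^{1,2}(Z)+\delta-r .$$
Moreover, $H^2(Y,\ZZ)$ is the subgroup of $H^2(Z,\ZZ)$ orthogonal to the curves.
\end{thm}

\section{K3 surfaces of genus 12}

Call a divisor on a K3 surface \emph{indecomposable} if it is not a sum of two divisors with $h^0\ge2$. The next statement is due to Mukai \cite[\S5]{Mu}. We need it for very special K3 surfaces, so we include a proof, which follows the vector bundle method of \cite{La,Mu}.

\begin{prop}\label{mukai}
Let $A$ be an ample indecomposable divisor with $A^2=22$ on a K3 surface $S$. Then $S$ is an anticanonical divisor of some $V_{22}$, say $V$, with $-K_V|_S=A$.
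\end{prop}

We start with the linear algebra.

\begin{lemm}\label{net}
Let $\dim U=7$, and let $N\subset\Lambda^2U$ be a three-dimensional subspace such that $N\wedge U$ contains no non-zero decomposable trivector. Then the section of $N^*\otimes\Lambda^2\mathcal Q$ defined by $N$ on the Grassmannian of three-dimensional quotients of $U$ is transversal to the zero section.
\end{lemm}

\begin{proof}
A bivector of rank $2$ or $4$ has a non-zero decomposable product with some vector. Hence all non-zero elements of $N$ have rank $6$.

We first show that $N\otimes U\to\Lambda^3U$ is injective. Suppose that $\sum_{i=1}^r\sigma_i\wedge u_i=0$, where the $\sigma_i\in N$ are independent and so are the $u_i$. Then $\sigma_i=\sum_j u_j\wedge a_{ij}$ with $a_{ij}$ symmetric modulo $U'=\langle u_1,\dots,u_r\rangle$. Rank $6$ forces $r=3$. The map $a\colon S^2\mathbb C^3\to U/U'$ kills a pencil of conics, hence a product of two linear forms. After changes of basis this gives a non-zero element $\sum u_j\wedge a_j$ of $N$ with $a_3\in U'$. Its rank is at most $4$, a contradiction. Therefore
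\begin{equation}\label{nodec}
\text{no non-zero element of $N\otimes U$ has zero or decomposable image in $\Lambda^3U$.}
\end{equation}

Now let $U\to Q$ be a zero of the section, with kernel $K$. Choose a splitting $U=K\oplus Q$, and let $\sigma'\in K\otimes Q$ be the mixed component of $\sigma\in N$. The differential of the section is the map $\operatorname{Hom}(K,Q)\to N^*\otimes\Lambda^2Q$ given by these components. If it is not surjective, there are independent $\sigma_i\in N$ and independent $f_i\in Q$ with $\sum_{i=1}^r\sigma_i'\wedge f_i=0$. Then $\sigma_i'=\sum_j k_{ij}\wedge f_j$ with $k_{ij}=k_{ji}\in K$. For $r\le2$ we get a bivector in dimension $5$ or a pencil of bivectors in dimension $6$. In both cases $N$ has a non-zero element of rank at most $4$. So $r=3$.

Triples $(\sigma_1,\sigma_2,\sigma_3)$ of this shape form a vector space, and the failure of \eqref{nodec} is a closed condition. To reach a contradiction it suffices to show that \eqref{nodec} fails for a general triple. A general four-dimensional subspace of $S^2Q$ is spanned by the squares of four vectors $l_1,\dots,l_4$ in general position. So for $\lambda\in Q^*$ we can write
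$$\sum_i\lambda(f_i)\sigma_i=\sum_a\lambda(l_a)\,k_a\wedge l_a+\sum_{a<b}\lambda(g_{ab})\,k_a\wedge k_b ,$$
where $k_1,\dots,k_4$ is a basis of $K$ and the $g_{ab}\in Q$ are general. Then
$$\sum_i\sigma_i\wedge f_i=\sum_{a<b}k_a\wedge k_b\wedge g_{ab}.$$
Any three of the $l_a$ are independent. By changing the splitting we can therefore add to each $g_{ab}$ an arbitrary element of $\langle l_a,l_b\rangle$. Given $f\in Q$ outside these six planes, we can arrange that
$$g_{ab}=\frac{p_{ab}}{[ab]}\,f,\qquad\text{where } [ab]=\det(l_a,l_b,f),\quad p_{ab}=\det(l_a,l_b,g_{ab}).$$
The resulting trivector is decomposable if
$$\frac{p_{12}p_{34}}{[12][34]}-\frac{p_{13}p_{24}}{[13][24]}+\frac{p_{14}p_{23}}{[14][23]}=0 .$$
The denominators are the three singular members of the pencil of conics through the $l_a$. So this is a quadratic equation on that pencil. For general $p_{ab}$ its roots are smooth conics, and a general point $f$ of such a conic is a solution.
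\end{proof}

\begin{proof}[Proof of Proposition \ref{mukai}]
Suppose that a torsion free sheaf $G$ of rank $r$ is generically generated by more than $r$ independent sections. It then defines a non-constant rational map to a Grassmannian, so $h^0(\det G)\ge2$. This applies to each non-zero torsion free quotient of a bundle $E$ which is globally generated outside a finite set and has $H^0(E^*)=0$.

By \cite{SD} and indecomposability, $|A|$ has no base points. Let $C\in|A|$ be smooth. For a special base point free line bundle $L$ on $C$, define $E$ by
$$0\to E^*\to H^0(L)\otimes\OO_S\to L\to0 .$$
By \cite[\S1]{La} we have $\det E=A$, $H^0(E^*)=0$ and $h^0(E)=h^0(L)+h^1(L)$. The bundle $E$ is generated outside the base points of $K_C-L$, and it is not simple if $h^0(L)h^1(L)>12$. In the last case $E$ has a non-zero endomorphism of non-maximal rank. Its image and its cokernel modulo torsion then give a decomposition of $A$, which is impossible. Removing base points does not decrease $h^0h^1$, so $h^0h^1\le12$ for all line bundles on $C$.

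By the Brill--Noether existence theorem, there is an $L$ of degree $10$ with $h^0(L)\ge3$. By the inequality just proved, $h^0(L)=3$, both $L$ and $K_C-L$ are base point free, and $L$ does not map $C$ to a conic. Thus $E$ is globally generated of rank $3$, and $U=H^0(E)$ has dimension $7$.

Let $M_L$ be the kernel of $H^0(L)\otimes\OO_C\to L$. Then $h^0(M_L^*)=h^0(M_L\otimes L)=3$, because the image of $C$ lies on no conic. By Serre duality, $H^0(L)\otimes H^0(K_C)\to H^0(L+K_C)$ is surjective. Hence
$$h^0(\Lambda^2E)=h^0(E^*(A))=3\cdot13-21=18 ,$$
and the kernel of $\Lambda^2U\to H^0(\Lambda^2E)$ contains a three-dimensional space $N$.

Three independent sections of $E$ have non-zero product in $H^0(A)$. Otherwise they generically generate a proper saturated subsheaf $F$, and $A=\det F+\det(E/F)$ is decomposable. So Lemma \ref{net} applies. The zero locus $V$ is a smooth deformation of the general one, hence a $V_{22}$.

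The bundle $E$ gives a finite morphism $\varphi\colon S\to V$ with $\varphi^*(-K_V)=A$. As $h^0(A)=13<h^0(-K_V)$, its image lies in some $S'\in|-K_V|$. The surface $S'$ is integral of degree $22$ and has trivial dualizing sheaf. So $\varphi$ is its normalization, and the conductor ideal is $\varphi_*\omega_S$. This ideal has a non-zero global section, so $S\cong S'$.
\end{proof}

\section{Bitransitions from curves on a K3 surface}

Let $V$ be a $V_{22}$, let $S\in|-K_V|$ be smooth, and put $A=-K_V|_S$. Take smooth irreducible curves $C_1,\dots,C_k$ on $S$, with repetitions allowed. Take also rational numbers $T$ and $t_j$ with $0<t_j<T$. We call $t_j$ the \emph{level} of $C_j$. Writing $a_+=\max(a,0)$, we define a path in $\Pic S\otimes\mathbb R$ by
$$P(t)=tA-\sum_j(t-t_j)_+\,C_j,\qquad 0\le t\le T .$$

\begin{prop}\label{criterion}
Assume that:
\begin{itemize}
\item[(i)] $\sum C_j=2A$ and $\sum t_jC_j=TA$, and the classes $C_j$ span a space of dimension $k-1$;
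\item[(ii)] members of the list with the same level are disjoint;
\item[(iii)] $P(t_j)\cdot C_j\ge0$ for all $j$, with equality for exactly $\delta\ge2$ indices, and each of these $\delta$ \emph{critical} curves occurs only once in the list.
\end{itemize}
Then there is a simply connected Calabi--Yau threefold $Y$, connected to $\mathcal X_{44}$ by a geometric bitransition, with $\Pic Y=\ZZ H$ and
$$h^{1,2}(Y)=21+\delta+\tfrac12\sum C_j^2 .$$
If $T,t_1,\dots,t_k$ generate the group $\frac1m\ZZ$, then
$$H^3=3m^3\int_0^TP(t)^2\,dt,\qquad c_2\cdot H=m\Bigl(24\,T+\sum P(t_j)\cdot C_j\Bigr).$$
\end{prop}

\begin{proof}
\emph{Step 1: the path.} We have $P(t)=tA$ near $0$, and by (i) $P(t)=(T-t)A$ near $T$. Let $C\subset S$ be an irreducible curve. The function $P(t)\cdot C$ is concave on each interval between the levels at which $C$ itself occurs. By (iii) it is positive on $(0,T)$, except when $C=C_j$ is critical and $t=t_j$.

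At such a zero the slope jumps from a negative integer to a positive one. By (ii) the jump equals $-C_j^2\le2$. So a critical curve is rational, and the two slopes are $-1$ and $1$.

\emph{Step 2: blowing up.} Let $u_1<\dots<u_l$ be the distinct levels, and put $u_0=0$ and $u_{l+1}=T$. Put $W_0=V$. Let $W_i$ be the blow-up of $W_{i-1}$ along the curves of level $u_i$, taken on the strict transform of $S$. This strict transform remains anticanonical and isomorphic to $S$, and we keep calling it $S$. For $u_i<t\le u_{i+1}$ define a divisor on $W_i$ by
$$L(t)=L(u_i)-(t-u_i)K_{W_i},\qquad L(0)=0 ,$$
where pull-backs are omitted. Then $L(t)|_S=P(t)$.

Let $C_j$ be critical of level $u_i$. By Step 1, its normal bundle in $W_{i-1}$ is an extension of $\OO(-1)$ by $\OO(-2)$, and this extension splits. The exceptional divisor over $C_j$ is therefore $\mathbb F_1$, and $S$ cuts on it a section of self-intersection $1$. The only curve of $\mathbb F_1$ disjoint from $S$ is the negative section $e_j$. By adjunction its normal bundle is $\OO(-1)^2$. The later blow-ups do not touch it.

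We claim that $L(t)$ is nef for $0<t<T$, and that the only irreducible curves on which it has degree zero are the $e_j$ with $t_j<t$ and the critical curves of level $t$. This is clear on $W_0$. Suppose that it holds for $L(u_i)$, and let $C\subset W_i$ be an irreducible curve. If $C\subset S$, we apply Step 1. Otherwise both terms of $L(t)\cdot C$ are non-negative. If both vanish, then $C$ misses $S$, so it is not a fibre of $W_i\to W_{i-1}$. It then maps onto a curve of degree zero for $L(u_i)$, and so it is one of the $e_j$. The claim follows.

Put $W=W_l$ and fix a rational $t\in(u_l,T)$. For large $a$ the divisor $aL(t)-K_W=aL(t+1/a)$ is nef and big. So $L(t)$ is semiample by the base point free theorem. It defines the contraction $W\to\bar W$ of the $\delta$ curves $e_j$ to nodes.

\emph{Step 3: the threefold $Z$.} By (i) we have $N_{S/W}=-A$. Glue $W$ to a second copy of $V$ along $S$, and call the result $X_0$. The pair $(L(t),-(T-t)K_V)$ defines a $\QQ$-line bundle $\mathcal L$ on $X_0$. It is the pull-back of an ample class on $\bar W\cup_SV$.

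There is also the blow-down $X_0\to X_0'=V\cup_SV$, which contracts no $e_j$. The sum of $\mathcal L$ and the pull-back of an ample class on $X_0'$ is therefore ample. By Theorem \ref{KN}, $X_0$ smooths to a Calabi--Yau threefold $Z$.

Topologically, $Z$ is obtained by gluing $W\setminus S$ and $V\setminus S$ along the circle bundle $B$ over $S$ with Euler class $A$. Since $A$ is primitive, $B$ is simply connected. The fundamental groups of both complements are normally generated by a fibre of $B$, so $\pi_1(Z)=1$. With integer coefficients we have
$$H^2(B)=H^2(S)/A,\qquad H^2(V\setminus S)=0,\qquad H^2(W\setminus S)=H^2(W)/[S].$$
The Mayer--Vietoris sequence now gives
\begin{equation}\label{H2}
H^2(Z,\ZZ)\cong\ker\bigl(H^2(W,\ZZ)\to H^2(S,\ZZ)\bigr).
\end{equation}
By (i) this group has rank $(k+1)-(k-1)=2$. Moreover,
$$\chi(Z)=\chi(W)+\chi(V)-48=-40-\sum C_j^2 .$$
Hence $h^{1,2}(Z)=22+\frac12\sum C_j^2$, in agreement with \cite{Le1}.

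\emph{Step 4: the transition to $Y$.} By Theorem \ref{blowdown}, the contraction $X_0\to\bar W\cup_SV$ deforms to a morphism $Z\to\bar Z$. The space $\bar Z$ is projective, because the ample class on the central fibre extends. The curves $e_j$ deform to $Z$, since their normal bundles have no $H^1$, and they are still contracted. A small deformation of a node is smooth or has one node. Thus $Z\to\bar Z$ contracts exactly $\delta$ curves to nodes.

These curves have degree zero on $\mathcal L$, and $Z$ is projective with $b_2=2$. So their classes are non-zero and proportional. As $\delta\ge2$, Theorem \ref{conifold} applies with $r=1$. It gives $Y$ with the stated fundamental group and Hodge numbers.

\emph{Step 5: the transition to $\mathcal X_{44}$.} Let $s$ be the linear form defining $S$. Then $X_0'$ is the divisor $w^2=s^2$ in the cone over $V$ in $\PP^{14}$. By Theorem \ref{blowdown}, $Z$ maps birationally onto a deformation $Z'$ of $X_0'$. The variety $Z'$ is normal and Gorenstein, with trivial dualizing sheaf and $h^1(\OO)=h^2(\OO)=0$. Since $H^2(\OO_{X_0'})=H^1(\OO_{X_0'}(1))=0$, this deformation takes place inside $\PP^{14}$.

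We check that the Hilbert scheme is smooth at the local complete intersection $X_0'$. Its normal bundle is an extension of the pull-back of $N=N_{V/\PP^{13}}$ by $\OO(2)$. So it is enough to show that $H^1(N)=H^1(N(-1))=0$. The first vanishing follows from the Euler sequence and the Nakano vanishing $H^2(T_V)=0$. By the Euler sequence again, $H^1(N(-1))$ is the kernel of
$$H^2(T_V(-1))=H^2(\Omega^2_V)\longrightarrow H^3(\Omega_V^3).$$
This map is the product with the hyperplane class, and it is an isomorphism.

Thus the Hilbert scheme is irreducible near $X_0'$. Its smooth members there include the double covers $w^2=s^2+\varepsilon g$, with $g$ a general quadric. Hence $Z'$ smooths to a member of $\mathcal X_{44}$.

\emph{Step 6: the invariants.} Let $E_j$ be the total transform of the exceptional divisor over $C_j$. Under \eqref{H2}, the class $\mathcal L$ corresponds to
$$L(T)=-TK_V-\sum(T-t_j)E_j .$$
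So $m\mathcal L$ is primitive, and it gives the generator $H$. It follows that $H^3=m^3L(T)^3$. The logarithmic tangent bundle of $(W,S)$ has second Chern class $c_2(W)$, so $c_2\cdot H=m\,c_2(W)\cdot L(T)$.

Now $\frac d{dt}L(t)^3=3P(t)^2$. The number $c_2(W_i)\cdot L(t)$ has derivative $c_1c_2=24$, and blowing up $C_j$ increases it by $P(t_j)\cdot C_j$. Both formulas follow.
\end{proof}

\section{Chains of rational curves}\label{chains}

Each rational curve in the list lowers $h^{1,2}(Y)$ by one. We shall find many of them in lattices introduced by Nikulin \cite{Ni}.

Let $\alpha\in(0,1)$ be a reduced fraction with denominator $r$. A \emph{chain of slope $\alpha$} is the negative definite root lattice $A_{r-1}$, in which the $i$-th simple root carries as its label the fractional part $\{i\alpha\}$. We consider the following five orthogonal sums $R$ of chains.
\begin{longtable}{c|l|c}
$n$& slopes & $s=\operatorname{rank}R$\\ \hline\hline\endhead
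2& $1/2$ eight times&8\\ \hline
3& $1/3$ six times&12\\ \hline
4& $1/4,\ 1/4,\ 1/4,\ 1/4,\ 1/2,\ 1/2$&14\\ \hline
5& $1/5,\ 1/5,\ 2/5,\ 2/5$&16\\ \hline
8& $1/8,\ 3/8,\ 1/4,\ 1/2$&18
\end{longtable}
Denote the simple roots by $\Theta_1,\dots,\Theta_s$ and their labels by $\tau_1,\dots,\tau_s$. Put
$$z_0=\sum(1-\tau_j)\Theta_j,\qquad z_1=\sum\tau_j\Theta_j,\qquad M=R+\ZZ z_0=R+\ZZ z_1 .$$
Along a chain, consecutive labels differ by $\alpha$ or by $\alpha-1$. This gives
$$z_i\cdot\Theta_j\in\{0,\pm1\},\qquad z_i^2=-\sum r\alpha(1-\alpha)=-4 ,$$
where the sum runs over the chains. For $0<a<n$, the minimum of $-y^2$ on the coset $az_1+R$ is $\sum r\{a\alpha\}(1-\{a\alpha\})$, which equals $4$ in every case. So $M$ is an even lattice with the same roots as $R$.

Next choose positive integers $d_1,\dots,d_s$ such that
\begin{equation}\label{degrees}
\sum\tau_jd_j\quad\text{and}\quad\sum(1-\tau_j)d_j\quad\text{are integers not exceeding }10 .
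\end{equation}
Let $\Lambda$ be the group $\ZZ A\oplus M$, with $A^2=22$ and $A\cdot\Theta_j=d_j$. It is an even lattice of signature $(1,s)$.

\begin{lemm}\label{K3}
There is a K3 surface $S$ with $\Pic S=\Lambda$ on which $A$ is ample and indecomposable. The classes $\Theta_j$, $\Gamma_0=A-z_0$ and $\Gamma_1=A-z_1$ contain smooth irreducible curves.
\end{lemm}

\begin{proof}
Let $\mathbb U$ be the hyperbolic plane. The orthogonal sum $\mathbb U\oplus M$ embeds primitively into the K3 lattice. Indeed, it is the Picard lattice of a general elliptic K3 surface with a section of order $n$ (see \cite{GS}): the chains come from the reducible fibres, and $z_0$ comes from the torsion section.

As $\mathbb U^\perp$ is unimodular, it contains a vector with products $d_j$ with the $\Theta_j$. Adding a suitable primitive vector of $\mathbb U$ makes its square equal to $22$. This embeds $\Lambda$ primitively. By the surjectivity of the period map, there is an $S$ with $\Pic S=\Lambda$. After reflections and a change of sign we may assume that $A$ is nef.

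For $D=aA+y$ with $y\in M$ we have
$$D^2=2a\,(A\cdot D)-22a^2+y^2 .$$
A root orthogonal to $A$ would have $a=0$. It would then be a root of $R$, and no root of $R$ has degree zero. So $A$ is ample.

The same formula shows that every irreducible curve has $a\ge0$. Those with $a=0$ are positive roots of $R$, and hence they are exactly the $\Theta_j$. In any decomposition of $A$ into two effective divisors, one summand therefore consists of curves $\Theta_j$ and has $h^0=1$. So $A$ is indecomposable.

By \eqref{degrees} we have $\Gamma_i^2=18-2A\cdot z_i\ge-2$ and $A\cdot\Gamma_i>0$. So $\Gamma_i$ is effective. Also $\Gamma_i\cdot\Theta_j\ge d_j-1\ge0$. Each member of $|\Gamma_i|$ has the form $C+y$, where $C$ is irreducible and $y$ is a sum of curves $\Theta_j$. Only finitely many $y$ can occur. If $y\ne0$, then
$$C^2=\Gamma_i^2-2\Gamma_i\cdot y+y^2<\Gamma_i^2 ,$$
so $\dim|C|<\dim|\Gamma_i|$. Thus the general member of $|\Gamma_i|$ is irreducible, and by \cite{SD} it is smooth.
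\end{proof}

By Proposition \ref{mukai}, the surface $S$ lies on a $V_{22}$. For a rational number $x>0$, give the curves $\Gamma_0$, $\Theta_j$, $\Gamma_1$ the levels $x$, $x+\tau_j$, $x+1$, and put $T=2x+1$. We have
$$\Gamma_0+\Gamma_1+\sum\Theta_j=2A,\qquad \Gamma_1+\sum\tau_j\Theta_j=A ,$$
and these $s+2$ curves span $\Lambda\otimes\QQ$. So condition (i) of Proposition \ref{criterion} holds. Condition (ii) holds because adjacent roots have different labels.

For $0\le\tau\le1$ we have
$$P(x+\tau)=xA+y(\tau),\qquad y(\tau)=\tau z_0-\sum(\tau-\tau_j)_+\Theta_j .$$
Since $y(0)=y(1)=0$, the inequality in (iii) is strict for $\Gamma_0$ and $\Gamma_1$. For $\Theta_j$ it reads $xd_j\ge w_j$, where $w_j=-y(\tau_j)\cdot\Theta_j$. Along a chain these numbers are as follows.
\begin{longtable}{c|c|c}
slope&$\tau_j$&$w_j$\\ \hline\hline\endhead
$1/r$&$(1,2,\dots,r-1)/r$&$(1,1,\dots,1)/r$\\ \hline
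$2/5$&$(2,4,1,3)/5$&$(2,1,1,2)/5$\\ \hline
$3/8$&$(3,6,1,4,7,2,5)/8$&$(3,2,1,3,1,2,3)/8$
\end{longtable}
In all five cases $\sum w_j=4$. We now take
$$x=\max_j\, w_j/d_j ,$$
and we let $\delta$ be the number of indices at which the maximum is attained. Put
$$e=\sum(d_j-1),\qquad q=\sum(d_j-1)\tau_j(1-\tau_j).$$

\begin{prop}\label{examples}
Assume \eqref{degrees} and $\delta\ge2$. Then there is a simply connected Calabi--Yau threefold $Y$ of Picard number one, connected to $\mathcal X_{44}$ by a geometric bitransition, with
$$h^{1,2}(Y)=39-2s-e+\delta,\qquad c_2\cdot H=m(20+92x),\qquad H^3=c+3m^3xq .$$
Here $m$ is the least common denominator of $x$ and $1/n$, and $c$ depends only on $n$ and $x$.
\end{prop}

\begin{proof}
We apply Proposition \ref{criterion}. The first formula follows from $\Gamma_0^2+\Gamma_1^2=36-2(s+e)$. The second follows from $\sum P(t_j)\cdot C_j=2xA^2-\sum w_j=44x-4$.

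For the third, note that $y(\tau)^2$ does not depend on the $d_j$. So the degrees enter $\int P^2$ only through the term
$$2x\int_0^1A\cdot y(\tau)\,d\tau=x\sum d_j\tau_j(1-\tau_j).\qedhere$$
\end{proof}

We describe the degrees by starting from $d_j=1$ and raising them by one, $e$ times in total. Since $\sum\tau_j=s/2$, condition \eqref{degrees} takes a simple form. The labels of the raised curves, counted with multiplicity, must add up to an integer $\sigma$ such that
$$\sigma\le10-s/2\qquad\text{and}\qquad e-\sigma\le10-s/2 .$$
In the examples we write $h=h^{1,2}(Y)$, and we count the different pairs $(h,q)$.

\begin{ex}\label{e8}
Let $n=8$ and $e=2$. Raise the curve of the chain of slope $1/2$, and the middle curve of one of the two long chains. Then $x=3/8$. If the long chain has slope $3/8$, then $\delta=2$ and $h=3$. If it has slope $1/8$, then $\delta=3$ and $h=4$, so that $\chi(Y)=-6$.
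\end{ex}

\begin{ex}
Let $n=5$. The raised labels, multiplied by $5$, may be any of
$$\emptyset,\ (1,4),\ (2,3),\ (1,1,3),\ (1,2,2),\ (1,1,4,4),\ (1,2,3,4),\ (1,3,3,3),\ (2,2,3,3).$$
The corresponding values of $25q$ are $0,8,12,14,16,16,20,22,24$. Each of the labels $2/5$ and $3/5$ is carried by two curves with $w_j=2/5$ and by two curves with $w_j=1/5$. If $b$ entries are equal to $2$ or $3$, we can therefore get $x=2/5$ with any $\delta$ between $\max(2,4-b)$ and $4$. Then $h=7-e+\delta$.

This gives $20$ cases and $19$ different pairs. The last quadruple gives $h=5,6,7$.
\end{ex}

\begin{ex}
Let $n=4$, and raise only curves in the chains of slope $1/4$. Then $x=1/2$, $\delta=2$ and $h=13-e$. The labels $1/4$, $1/2$, $3/4$ may be raised with multiplicities
\begin{gather*}
(0,b,0),\ b=0,2,4,6;\qquad (1,b,1),\ b=0,2,4;\qquad (2,b,0),\ b=1,3;\\
(2,b,2),\ b=0,2;\qquad(3,1,1);\qquad(3,0,3).
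\end{gather*}
This gives $13$ different pairs, and all the values $7\le h\le11$.
\end{ex}

\begin{ex}
Let $n=3$. Raise the labels $1/3$ and $2/3$ with multiplicities
$$(0,0),\ (1,1),\ (3,0),\ (2,2),\ (4,1),\ (6,0),\ (5,2)\ \text{ or }\ (4,4).$$
If $\nu$ distinct curves are raised, then $x=1/3$, $\delta=12-\nu$ and $h=27-e-\nu$. For $e=3,6$ any $1\le\nu\le e$ is possible. For the other positive $e$, any $2\le\nu\le e$ is possible. Together with $e=0$ this gives $31$ pairs. For $e=8$ and $\nu=7$ we get $h=12$.
\end{ex}

\begin{ex}\label{e2}
Let $n=2$. Then $e$ can be any even number up to $12$, and $h=23-e+\delta$. We get $x=1/2$ with $(e,\delta)=(0,8)$, and with any $\max(2,8-e)\le\delta\le7$ when $e>0$. These are $31$ pairs. The choices $e=12,6,4,2$ give all the values $13\le h\le28$.

If all eight curves are raised, we get $x=1/4$ with $(e,\delta)=(8,8)$, and with any $16-e\le\delta\le7$ when $e=10,12$. These are $7$ more pairs.
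\end{ex}

We collect the invariants in a table. The constant terms of $H^3$ are obtained by integrating $P(t)^2$. They are not used in the proofs.
\begin{longtable}{c|c|c|c|c|c}
$n$&$x$&$h^{1,2}$&$H^3$&$c_2\cdot H$&pairs $(h,q)$\\ \hline\hline\endhead
8&$3/8$&$3,\ 4$&$7984$&436&2\\ \hline
5&$2/5$&$7-e+\delta$&$2090+150q$&284&19\\ \hline
4&$1/2$&$13-e$&$1656+96q$&264&13\\ \hline
3&$1/3$&$15-e+\delta$&$296+27q$&152&31\\ \hline
2&$1/2$&$23-e+\delta$&$192+12q$&132&31\\ \hline
2&$1/4$&$23-e+\delta$&$340+48q$&172&7
\end{longtable}

\section{Connection with the quintic}

It remains to place $\mathcal X_{44}$ in the web.

\begin{lemm}\label{octic}
The family $\mathcal X_{44}$ and the family of double octics are connected by a geometric bitransition.
\end{lemm}

\begin{proof}
Let $F$ be the blow-up of $\PP^3$ along a general smooth rational quintic curve. This curve is cut out by quartics, so $|-K_F|$ has no base points. By \cite[Thm.~1.2, type (I)]{Pr}, the anticanonical model $\bar F$ is a one-nodal Fano threefold of degree $22$ and Picard number one. It has a smoothing by \cite{Na}. The Picard number is constant in this smoothing by \cite{JR}, so the smooth fibres are $V_{22}$'s.

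The double cover of $F$ branched along a general member of $|-2K_F|$ is a Calabi--Yau threefold. It maps birationally onto a double cover of $\PP^3$ branched along an irreducible octic, and this cover smooths to a double octic. It also maps birationally onto a double cover of $\bar F$. Since $H^1(-2K_{\bar F})=0$, the branch divisor extends to the smoothing of $\bar F$. So the second cover smooths to a member of $\mathcal X_{44}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each threefold of Section \ref{chains} is connected to $\mathcal X_{44}$ by one bitransition. Lemma \ref{octic} gives a second bitransition, to the double octic. Projecting a quintic from a triple point gives a third, between the double octic and the quintic (see \cite[Section~2]{MK}).

Examples \ref{e8}--\ref{e2} cover all $h$ with $3\le h\le28$. The six rows of the last table have different values of $c_2\cdot H$. Within a row, different pairs $(h,q)$ give different pairs $(b_3,H^3)$. All three numbers are homeomorphism invariants; for $c_2=-p_1/2$ this is Novikov's theorem on rational Pontryagin classes. Hence we obtain at least $2+19+13+31+31+7=103$ topological types.
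\end{proof}

\begin{rem}\label{limits}
A conifold transition strictly increases $h^{1,2}$. So it never ends at a threefold with $h^{1,2}=0$. To reach $h^{1,2}=1$ it must start from a rigid threefold, and the smoothings in Theorem \ref{KN} are never rigid. The value $2$ would follow from Proposition \ref{criterion}, given $21$ rational curves with $\delta=2$. We have not found such a configuration. Thus $1$ and $2$ are the only positive values below $29$ that we leave open.
\end{rem}

\end{document}
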